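\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}\newcommand{\VV}{\mathbb V}\newcommand{\OO}{\mathcal O}
\newcommand{\frkp}{\mathfrak p}\newcommand{\frkm}{\mathfrak m}
\newcommand{\cH}{\mathcal H}\newcommand{\cF}{\mathcal F}\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}\newcommand{\cE}{\mathcal E}\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SP}{\mathrm{Sp}}\newcommand{\GSp}{\mathrm{GSp}}\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\St}{\mathrm{St}}\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\End}{\mathrm{End}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\md}{\mathrm{mid}}
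\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Harder's conjecture in higher degree and Selmer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a primitive form of weight $\lambda+\mu+1$ for $\SL_2(\ZZ)$, and let $F$ be a cuspidal Hecke eigenform for $\SP_{n-2}(\ZZ)$, where $n\ge2$. Let $\frkp$ lie above a regular prime which is large compared with $n$ and the weights, and suppose that the residual Galois representations have large image. We prove that $\SP_n(\ZZ)$ has a cuspidal Hecke eigenform of the expected weight whose standard $L$-function is congruent to $L(s,F,\St)L(s+\lambda,f)L(s+\mu,f)$ modulo $\frkp$ if and only if the Selmer group attached to the critical value $L(\lambda+1,\St(F)\otimes f)$ is non-zero. Consequently, for such $\frkp$, the Bloch-Kato conjecture implies the congruences modulo $\frkp$ conjectured by Harder in degree two, by Bergstr\"om, Faber and van der Geer in degree three, and by Bergstr\"om and Dummigan for the Levi subgroup $\GL_2\times\SP_{n-2}$ in every degree.
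\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a primitive form of weight $2k+j-2$ for $\SL_2(\ZZ)$. Harder \cite{Ha} conjectured that if a large prime ideal $\frkp$ divides the algebraic part of $L(k+j,f)$, then some Hecke eigenform $G$ in $S_{(k+j,k)}(\SP_2(\ZZ))$ satisfies
\[a(\ell,G)\equiv a(\ell,f)+\ell^{k+j-1}+\ell^{k-2}\mod\frkp .\]
Here $a(\ell,G)$ is the eigenvalue of $T(\ell)$. The first example was proved by Chenevier and Lannes \cite{CL}. Atobe, Chida, Ibukiyama, Katsurada and Yamauchi \cite{ACIKY1,ACIKY2} proved the conjecture for even $k$ and $j\equiv0\bmod4$, under conditions which include the indivisibility by $\frkp$ of four further $L$-values and of a Fourier coefficient of a Klingen-Eisenstein series. Other lifts are used in the same spirit in \cite{KL,KT}.

Harder's conjecture has a counterpart in every degree $n\ge2$. Let ${\bf k}=(k_1,\ldots,k_n)$ with $k_1\ge\cdots\ge k_n\ge n+1$, and put $\lambda_a=k_a-a$. Choose two consecutive terms
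\[\lambda=\lambda_i,\qquad\mu=\lambda_{i+1},\qquad\text{with }j:=\lambda-\mu-1\text{ positive and even}.\]
Let $f$ be a primitive form in $S_{\lambda+\mu+1}(\SL_2(\ZZ))$. Put $r=n-2$, and let $F$ be a Hecke eigenform in $S_{(l_1,\ldots,l_r)}(\SP_r(\ZZ))$, where the numbers $l_a-a$ are the remaining $\lambda_a$. If $r=0$, we put $L(s,F,\St)=\zeta(s)$.

\begin{conjecture}\label{conj}
Suppose that a large prime ideal $\frkp\mid p$ divides the algebraic part of $L(\lambda+1,\St(F)\otimes f)$. Then there is a Hecke eigenform $G\in S_{\bf k}(\SP_n(\ZZ))$ such that, for all primes $\ell\ne p$,
\begin{equation}
L_\ell(X,G,\St)\equiv L_\ell(X,F,\St)\,L_\ell(\ell^{-\lambda}X,f)\,L_\ell(\ell^{-\mu}X,f)\tag{H}
\end{equation}
modulo a prime ideal above $\frkp$.
\end{conjecture}

For $n=3$ this corresponds to the congruences of Eisenstein type found experimentally by Bergstr\"om, Faber and van der Geer \cite[Section 10]{BFG} in collaboration with Harder and Mellit (see also \cite{BDM}). For general $n$ it is the case $\GL_2\times\SP_{n-2}$ of the conjecture of Bergstr\"om and Dummigan \cite{BD}.

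Ribet's method \cite{Ri1} leads from such a congruence to an element of a Selmer group (cf.\ \cite{DIK,BD}). The Bloch-Kato conjecture predicts the same element, and so the two conjectures are consistent. In this paper we go in the opposite direction, and construct the cusp form from the Selmer group.

\begin{theorem}[cf.\ Theorem \ref{main}]\label{intro}
Let $T$ be a lattice in $\rho_{F,\St}\otimes\rho_f(\lambda+1)$. Under the conditions of Theorem \ref{main}, a Hecke eigenform $G\in S_{\bf k}(\SP_n(\ZZ))$ satisfying {\rm(H)} exists if and only if $\Sel(\QQ,T)\ne0$.
\end{theorem}

The conditions are a lower bound for $p$, the largeness of the residual image, and two cyclotomic conditions which hold for regular primes. There is no condition on Fourier coefficients, on other $L$-values of $f$ or $F$, on congruence primes or on ordinarity.

Thus, under these conditions, Conjecture \ref{conj} is equivalent to the assertion that divisibility of the $L$-value forces $\Sel(\QQ,T)\neq0$. This is an instance of the Bloch-Kato conjecture, and we do not prove it. In particular, Theorem \ref{intro} for $n=2$ does not contain the main theorem of \cite{ACIKY2}. We also do not treat congruences modulo powers of $\frkp$.

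Our method uses no explicit lift. It has three ingredients. The first is the description of the cohomology of Shimura varieties through the categorical local Langlands correspondence, given in the preprints of Zhu \cite{Zh} and Yang and Zhu \cite{YZ}. Yang \cite{Ya} used this correspondence to prove Ihara's lemma for definite unitary groups. We deduce from it a level raising theorem and a form of Mazur's principle (cf.\ \cite{Ri2}) at an Eisenstein maximal ideal. The second ingredient is an endoscopic cusp form of prime level which satisfies (H). Starting from this form we add many primes to the level. The third ingredient removes the primes again. If a prime cannot be removed, then the Eisenstein ideal has few generators up to radical. On the other hand, in a Taylor-Wiles family each added prime increases the codimension of the Eisenstein locus by one. Krull's height theorem compares the two numbers. The idea of making the reducible locus small goes back to Skinner and Wiles \cite{SW}. This argument stops short of level one by exactly one prime, and the Selmer group removes that prime.

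The plan is as follows. Section 2 recalls Galois representations, and Section 3 states the results. Section 4 defines the primes that we add to the level. Sections 5 and 6 treat the cohomology of Siegel modular varieties and its monodromy. Section 7 contains the two estimates for the Eisenstein ideal. The proofs are completed in Sections 8 and 9.

\smallskip
{\sc Notation.} We follow \cite{ACIKY2} for modular forms and their Euler factors. In particular $\SP_n$ consists of matrices of size $2n$. We fix $\bar\QQ_p\cong\mathbb C$ inducing $\frkp$. Let $\OO$ be the ring of integers of a finite extension of $\QQ_p$, with prime element $\varpi$ and residue field $\FF$; we enlarge it finitely many times without comment. A bar denotes reduction modulo $\varpi$. The cyclotomic character $\chi$ has Hodge-Tate weight $1$, and $\omega$ is the Teichm\"uller lift of $\bar\chi$. We write $\Frob_\ell$ for an arithmetic Frobenius, $\sigma_\ell$ for a generator of tame inertia at $\ell$, and $\mathcal C_p$ for the $p$-part of the class group of $\QQ(\zeta_p)$.

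\section{Galois representations}

As in \cite{ACIKY2}, we assume Arthur's classification \cite{Ar}. Together with \cite[Theorem 2.1.1]{BLGGT}, \cite{BC2} and \cite{Ca}, it gives the following.

\begin{theorem}\label{galois}
Let $\Pi$ be a discrete automorphic representation of $\SP_n(\mathbb A_\QQ)$ which is unramified at $p$ and has infinitesimal character $\{0,\pm\lambda_1,\ldots,\pm\lambda_n\}$. Let $\boxplus_a\pi_a[d_a]$ be its $A$-parameter.
\begin{enumerate}
\item The standard $L$-function of $\Pi$ is that of a semi-simple representation $\rho_\Pi$ of $G_\QQ$ of dimension $2n+1$. It is crystalline at $p$ with Hodge-Tate weights $0,\pm\lambda_1,\ldots,\pm\lambda_n$. Each $\pi_a[d_a]$ contributes $d_a$ consecutive Tate twists of one representation.
\item If all $d_a=1$, then $\Pi$ is cuspidal and tempered, and $\rho_\Pi$ is pure of weight $0$ with values in $\SO_{2n+1}(\bar\QQ_p)$. For $\ell\ne p$, its restriction to $G_{\QQ_\ell}$ corresponds to the $L$-parameter of $\Pi_\ell$.
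\end{enumerate}
\end{theorem}

We normalize $\rho_f$ by $\det\rho_f=\chi^{-\lambda-\mu}$, and put
\[S=\rho_{F,\St},\qquad U=\rho_f(\mu),\qquad\bar\rho=\bar U\oplus\bar S\oplus\bar U^\vee .\]
Then $U^\vee=\rho_f(\lambda)$ and $\det U=\chi^{-j-1}$. The congruence (H) says that $\bar\rho_{G,\St}^{\rm ss}=\bar\rho$.

We call a finite $\OO[G_{\QQ_p}]$-module \emph{Fontaine-Laffaille} if it is a subquotient of a crystalline representation with weights in $[-\lambda_1,\lambda_1]$. We shall have $2\lambda_1\le p-2$, so that \cite{FL} gives the following facts. The weights of such a crystalline representation are determined by its reduction. A Fontaine-Laffaille extension between the reductions of two such lattices lifts to a crystalline extension of the lattices. The Fontaine-Laffaille deformation problem is formally smooth.

For a lattice $T$, we denote by $\Sel(\QQ,T)\subset H^1(\QQ,T\otimes\QQ_p/\ZZ_p)$ the Bloch-Kato Selmer group \cite{BK}.

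\section{Main results}

We keep the notation of Section 1, and suppose that $j\ge4$ if $n=2$. Let $\Omega_{2r+1}(\FF_p)$ be the commutator subgroup of $\SO_{2r+1}(\FF_p)$.

\begin{theorem}\label{main}
Suppose that the following conditions hold:
\begin{itemize}
\item[(C.1)] $p>2k_1+3$, and $p>3^{n+2}$ if $n\ge3$;
\item[(C.2)] in suitable bases, the image of $(\bar\rho_f,\bar\rho_{F,\St},\bar\chi)$ contains a subgroup of $\GL_2(\FF_p)\times\SO_{2r+1}(\FF_p)\times\FF_p^\times$ which contains $\SL_2(\FF_p)\times\Omega_{2r+1}(\FF_p)\times\{1\}$ and maps onto $\FF_p^\times$;
\item[(C.3)] $p$ does not divide $\zeta(-1-j)$, and $\#\mathcal C_p^{\omega^{-j}}=1$.
\end{itemize}
Let $T$ be a $G_\QQ$-stable lattice in $\rho_{F,\St}\otimes\rho_f(\lambda+1)$. Then the following are equivalent:
\begin{enumerate}
\item $\Sel(\QQ,T)\ne0$;
\item some Hecke eigenform $G\in S_{\bf k}(\SP_n(\ZZ))$ satisfies {\rm(H)}.
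\end{enumerate}
For every such $G$, the image of $\rho_{G,\St}$ is Zariski dense in $\SO_{2n+1}$.
\end{theorem}

In degrees two and three we recover the congruences in their usual shape.

\begin{corollary}\label{spinor}
Suppose that {\rm(C.1)--(C.3)} hold and that $\Sel(\QQ,T)\ne0$. Then the form $G$ satisfies the following congruences for all $\ell\ne p$.
\begin{enumerate}
\item If $n=2$, then $a(\ell,G)\equiv a(\ell,f)+\ell^\lambda+\ell^\mu$.
\item If $n=3$ and $p>2(\lambda_1+\lambda_2+\lambda_3)+1$, then
$a(\ell,G)\equiv a(\ell,F)\bigl(a(\ell,f)+\ell^\lambda+\ell^\mu\bigr)$.
\end{enumerate}
\end{corollary}

\begin{remark}
(1) Condition (C.3) holds for regular $p$. It is a part of the conditions (C.6) and (C.7) of \cite{ACIKY2}.

(2) Let $\frkp$ have degree one. For $n=2$, (C.2) says that the image of $\bar\rho_f$ contains $\SL_2(\FF_p)$. For $n=3$, it holds by Goursat's lemma if the images of $\bar\rho_f$ and $\bar\rho_F$ contain $\SL_2(\FF_p)$ and $\bar\rho_F$ is not a twist of $\bar\rho_f$.

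(3) The theorem also proves the vanishing of $\Sel(\QQ,T)$ whenever (H) can be excluded, for instance when $S_{\bf k}(\SP_n(\ZZ))$ is zero or is spanned by forms with non-simple $A$-parameter.
\end{remark}

\section{Preliminary results}

From now on we assume (C.1)--(C.3). Since $j+2\le\lambda_1$, we have $2j+8<p-1$. Fix a generator $c$ of $\FF_p^\times$. We write elements of the diagonal torus of $\SO_{2n+1}$ as $t=(t_1,\ldots,t_n)$, where $t_1,t_2$ are the eigenvalues on $\bar U$. Let $\mathbf e_1,\ldots,\mathbf e_n$ be the coordinate characters, and define roots
\[\beta_\pm=\pm(\mathbf e_1-\mathbf e_3)\quad(n\ge3),\qquad\beta_\pm=\pm\mathbf e_1\quad(n=2).\]

\begin{definition}
An element $\gamma\in G_\QQ$ is \emph{admissible of sign $\pm$} if $\bar\chi(\gamma)=c$ and $t=\bar\rho(\gamma)$ satisfies
\[t^{\beta_\pm}=c,\qquad t^{2\alpha}\notin\{1,c^2\}\ \text{ for all }\alpha\in\{0,\pm1\}^n\setminus\{0,\beta_\pm\}.\]
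It is \emph{auxiliary of type $\epsilon\in\{\pm1\}$} if $\bar\chi(\gamma)=\epsilon$, $\bar S(\gamma)^2=1$, and $\bar U(\gamma)$ has eigenvalues $c,\epsilon c^{-1}$. We use the same words for a prime $\ell\nmid2p$ if they apply to $\Frob_\ell$.
\end{definition}

\begin{lemma}\label{elements}
Admissible elements of both signs and auxiliary elements of both types exist. There are also $z_0,z_1\in G_\QQ$ at which $(\bar U,\bar S,\bar\chi)$ takes the values $(-1,1,1)$ and $(c^{-j-1},1,c^2)$.
\end{lemma}
\begin{proof}
By (C.2) we may prescribe $\bar\chi(\gamma)$ freely. We may then prescribe $\bar U(\gamma)\in\GL_2(\FF_p)$ and $\bar S(\gamma)\in\SO_{2r+1}(\FF_p)$, subject only to a given determinant and a given spinor norm. The latter can be taken trivial if $\bar\chi(\gamma)$ is a square. For $r\ge1$ there are involutions of either spinor norm. This gives everything except the admissible elements.

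For these put $t_1=c^{\pm1}t_3$ and $t_2=c^{-j-1}t_1^{-1}$, with $t_3=1$ if $n=2$. Suppose that $\alpha\ne0,\pm\beta_+$ and that $t^\alpha$ does not involve $t_3,\ldots,t_n$. Then $t^\alpha=c^{\pm e}$ with $2\le e\le j+3$, so the required condition holds. For $n\ge3$ choose $t_3,\ldots,t_n$ successively. The remaining conditions exclude at most $90$ values of $t_3$ and at most $2\cdot3^a$ values of $t_a$ for $a\ge4$. By (C.1), a value remains in each square class.
\end{proof}

Put $A_+=\Hom(S,U)$ and $A_-=\Hom(U,S)$. Their reductions are absolutely irreducible and not isomorphic, and $\beta_\pm$ is a weight of $\bar A_\pm$. At $p$ we impose on $\bar A_\pm$ the image of the integral $H^1_f$ of $A_\pm$, and on $\bar A_\pm^\vee(1)$ the dual condition.

The letter $\Sigma=\Sigma_+\sqcup\Sigma_-$ always denotes a finite set of admissible primes, divided according to sign. Let $h_\pm(\Sigma)$ be the dimension of the Selmer group of $\bar A_\pm$ with no condition at $\Sigma_\pm$. Let $\delta_\pm(\Sigma)$ be the dimension of the group of Selmer classes of $\bar A_\pm^\vee(1)$ which vanish at the primes of $\Sigma_\pm$.

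\begin{lemma}\label{wiles}
We have $h_\pm(\Sigma)=\#\Sigma_\pm+\delta_\pm(\Sigma)$ and $\delta_+(\emptyset)=\dim_\FF\Sel(\QQ,T)[\varpi]$.
\end{lemma}
\begin{proof}
Apply the Greenberg-Wiles formula \cite[Section 2.3]{DDT}. No Hodge-Tate weight of $S$ lies in $[\mu,\lambda]$, so $A_\pm$ has exactly $2r+1$ positive weights. As $U$ is odd, the terms at $p$ and $\infty$ cancel. Each prime of $\Sigma_\pm$ contributes $1$. Finally $T$ is a lattice in $A_+^\vee(1)$, and $\bar T$ has no invariants.
\end{proof}

\begin{lemma}\label{cheb}
Let $\rho$ be a $p$-adic representation with $\bar\rho$ as its semi-simplified reduction. There is an admissible $\gamma$ of a given sign $\pm$ such that $\rho(\gamma)$ and $\chi(\gamma)$ have finite order prime to $p$. Given $0\ne\xi\in H^1(\QQ,\bar A_\pm^\vee(1))$, we can also arrange that $\xi(\gamma)\notin(\gamma-1)\bar A_\pm^\vee(1)$.
\end{lemma}
\begin{proof}
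Let $\gamma_1$ be the prime-to-$p$ part of an admissible element. It has the first property. Let $L$ be the field cut out by $\rho$ and $\chi$, and $P$ the kernel of $(\bar\rho,\bar\chi)$ on $\mathrm{Gal}(L/\QQ)$. The irreducible quotients of the Frattini quotient of $P$ are constituents of the $\FF_p[G_\QQ]$-module $\End(\bar\rho)$. On those where $z_0$ acts by $-1$, the element $z_1$ acts by $c^{j+1}$ or $c^{-j-1}$. On $\bar A_\pm^\vee(1)$ these elements act by $-1$ and $c^{2\pm(j+1)}$. Hence there is no non-zero equivariant map $P\to\bar A_\pm^\vee(1)$. Since $z_0$ is central modulo $P$, it follows that $H^1(\mathrm{Gal}(L/\QQ),\bar A_\pm^\vee(1))=0$. Thus $\xi(G_L)$ spans $\bar A_\pm^\vee(1)$. As $\gamma_1-1$ is not surjective, $\gamma=\gamma'\gamma_1$ works for some $\gamma'\in G_L$.
\end{proof}

\section{Cohomology of Siegel modular varieties}

Put $d=n(n+1)/2$ and $w=\lambda_1+\cdots+\lambda_n$. Unless stated otherwise, a level is an open subgroup $K=\prod K_\ell$ of $\GSp_n(\hat\ZZ)$ which contains the scalars and $\GSp_n(\ZZ_p)$. Let $X_K$ be the Siegel modular stack over $\QQ$ of level $K$. Its stabilizers have order prime to $p$. Let $\VV$ be the $\OO$-local system of weight $w-d$ attached to the Weyl module of highest weight $(k_a-n-1)_a$. By (C.1), this module is irreducible modulo $\varpi$, so $\VV$ is self-dual up to twist.

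Let $\frkm$ be the maximal ideal defined by $\bar\rho$ in the spherical Hecke algebra of $\SP_n$ outside a finite set of primes. Put
\[H=H^d(X_{K,\bar\QQ},\VV)_\frkm,\qquad H_c=H^d_c(X_{K,\bar\QQ},\VV)_\frkm,\qquad H_!=\mathrm{Im}(H_c\to H).\]
We add $(K)$ when the level has to be specified. We use the following case of the main theorem of \cite{YZ}.

\begin{theorem}[Yang-Zhu]\label{vanishing}
Let $p>2n$, and let $K$ be any neat open compact subgroup which is hyperspecial at a prime $\ell\nmid2p$. Localize at a Satake parameter at $\ell$ over $\bar\FF_p$ on which no root takes the value $\ell$. Then $H^a(X_K,\bar\FF_p)$ vanishes for $a<d$, and $H^a_c(X_K,\bar\FF_p)$ vanishes for $a>d$.
\end{theorem}

No root takes the value $c^2$ on $\bar\rho(z_1)$, so the theorem applies to $\frkm$. It applies likewise to $\bar S$ in degree $r$. The Hochschild-Serre spectral sequence extends it to all levels and to torsion coefficient systems.

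\begin{lemma}\label{boundary}
The localized cohomology of $\VV$, with or without compact support, is torsion-free and concentrated in degree $d$. The quotient $H/H_!$ is torsion-free. Its systems of eigenvalues have Galois representations $U'\oplus S'\oplus U'^\vee$, where $U'$ and $S'$ lift $\bar U$ and $\bar S$ and are pure of weights $j+1$ and $0$.
\end{lemma}
\begin{proof}
Let $\partial$ be the Borel-Serre boundary. By \cite[Chapter V]{Sc}, a stratum with Levi subgroup $\prod\GL_{a_b}\times\SP_{r'}$ can contribute at $\frkm$ only if $\bar\rho=\bigoplus(\tau_b\oplus\tau_b^\vee)\oplus\tau_0$ with $\dim\tau_b=a_b$. So only the parabolic subgroup $MN$ with $M=\GL_2\times\SP_r$ contributes. Its contribution is computed by spectral sequences
\[E_2^{a,b}=H^a(\Gamma_M,H^b(\Gamma_N,\VV)).\]
The groups $H^b(\Gamma_N,\VV)$ are torsion-free by the integral Kostant theorem \cite{PT}, which applies since $\lambda_1+\lambda_2<p$. As $\bar U$ and $\bar S$ are irreducible, the boundary for $M$ does not contribute. By Theorem \ref{vanishing}, the localized $E_2^{a,b}$ is therefore torsion-free, and zero unless $a=1+r(r+1)/2$.

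A class in characteristic zero comes from cusp forms on $M$ of level prime to $p$. It gives a crystalline representation $U'\oplus S'\oplus U'^\vee$ with weights $0,\pm\lambda_a$, and $U'$ has the same weights as $U$. So the Kostant constituent has $\GL_2$-parameter $(\lambda,-\mu)$ or $(\mu,-\lambda)$. These occur for $b=2r+1$ and $b=2r+2$. Hence $H^*(\partial,\VV)_\frkm$ is torsion-free and lies in degrees $d-1$ and $d$. Theorem \ref{vanishing} and the long exact sequence give the lemma.
\end{proof}

It follows that the Poincar\'e pairing on $H_!$ is perfect. It also follows that, for $K'$ normal in $K$, the modules $H(K')$ and $H_c(K')$ are projective over $\OO[K/K']$, with coinvariants $H(K)$ and $H_c(K)$.

By a \emph{form} we mean a system $\Pi$ of Hecke eigenvalues occurring in $H_!\otimes\bar\QQ_p$. Comparing determinants, we see that $\bar U^\vee\not\cong\bar U(\pm1)$. Hence every discrete representation belonging to $\frkm$ has all $d_a=1$. So $H_!\otimes\bar\QQ_p$ is the cuspidal cohomology at $\frkm$, and Theorem \ref{galois} (2) applies to every form. We call $\Pi$ \emph{dense} if the image of $\rho_\Pi$ is Zariski dense in $\SO_{2n+1}$.

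\begin{lemma}\label{dense}
If a form $\Pi$ is not dense, then $\rho_\Pi$ is the direct sum of two representations with semi-simplified reductions $\bar U\oplus\bar U^\vee$ and $\bar S$.
\end{lemma}
\begin{proof}
Replace $z_0$ by its prime-to-$p$ part. Then $z=\rho_\Pi(z_0)$ is an involution, and we must show that it is central in the image. Let $\mathfrak g$ be the Lie algebra of the Zariski closure of the image. Suppose that $z$ has the eigenvalue $-1$ on $\mathfrak g$. Then $\bar A_+$ or $\bar A_-$ occurs in the reduction of $\mathfrak g$, and both occur because $\mathfrak g$ is reductive, hence self-dual. So $\mathfrak g$ contains the whole $(-1)$-eigenspace of $z$ in $\mathfrak{so}_{2n+1}$. This space generates $\mathfrak{so}_{2n+1}$, a contradiction.

Thus $z$ and each conjugate $z'$ of $z$ in the image centralize $\mathfrak g$. By Sen's theorem $\mathfrak g$ contains an element with distinct eigenvalues, so $z$ and $z'$ commute. Then $zz'$ has order at most two and lies in a pro-$p$ group. Hence $z'=z$.
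\end{proof}

The weights of the spin representation are the $\nu\in\{\pm\frac12\}^n$. Fix an eigenspace of the Hecke algebra of $\GSp_n$ in $H\otimes\bar\QQ_p$, and let $\rho$ be the associated representation of dimension $2n+1$. The congruence relation \cite[Chapter VII]{FC} and the Chebotarev density theorem give:
\begin{itemize}
\item[(ES)] for every $\gamma\in G_\QQ$ there is a lift of $\rho(\gamma)$ to $\GSpin_{2n+1}$, with similitude $\chi(\gamma)^{-w}$, whose spin eigenvalues include all eigenvalues of $\gamma$ on the eigenspace.
\end{itemize}

\begin{lemma}\label{spin}
Let $\Pi$ be a form for which the Zariski closure $\cG$ of the image of $\rho_\Pi$ is $\SO_{2n+1}$ or $\SO_4\times\SO_{2r+1}$. Let $W$ be an irreducible Galois constituent of the $\Pi$-part of $H_!\otimes\bar\QQ_p$. Then $W$ is a summand of $\mathrm{spin}\circ\tilde\rho$, for a lift $\tilde\rho$ of $\rho_\Pi$ with similitude $\chi^{-w}$. In the first case $W$ is the whole spin representation, and $\rho_\Pi$ is a summand of $W\otimes W(w)$. In the second case $W$ is the sum of the weight spaces with a fixed sign of $\nu_1\nu_2$.
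\end{lemma}
\begin{proof}
Let $\cG'$ be the Zariski closure of the image of $G_\QQ$ in $\GL(W)\times\cG\times\mathbb G_m$, the last map being $\chi$. Condition (ES) is closed, so it holds on $\cG'$. An element $(u,1,x)$ of the kernel of $\cG'\to\cG$ therefore has only one eigenvalue on $W$, and it is a square root of $x^{-w}$. This kernel is normal and $W$ is irreducible, so the kernel acts by scalars. Hence $W$ is an irreducible representation of the simply connected cover of $\cG$, and $\cG'$ is generated by the kernel and the image of this cover. By (ES) the weights of $W$ are spin weights. These are minuscule, and the assertions follow.
\end{proof}

Let $\gamma$ be admissible and $t=\bar\rho(\gamma)$. The numbers $t^{2\nu}$ are distinct. By (ES) we have $H=\bigoplus_\nu H_\nu$, where $\gamma^2\chi(\gamma)^w$ has the residual eigenvalue $t^{2\nu}$ on $H_\nu$. The same holds for $H_c$ and $H_!$. We call $\nu$ \emph{middle} if $\nu_1+\nu_2=0$.

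\begin{lemma}\label{middle}
If $\nu$ is middle, then $H_\nu\subset H_!$.
\end{lemma}
\begin{proof}
We may take $\gamma$ to be a Frobenius element at a good prime. The part of weight $w$ of $H\otimes\QQ$ is the image of the intersection cohomology of the minimal compactification, that is, of the $L^2$-cohomology. At $\frkm$ this is cuspidal. So $H/H_!$ has no eigenvalue of weight $w$. By Lemma \ref{boundary} and (ES), an eigenvalue on $(H/H_!)_\nu$ would have weight $w$.
\end{proof}

We fix one admissible element, and let $H^\md$ be the sum of the $H_\nu$ over its middle weights. Every dense form occurring in $H_!$ occurs in $H^\md$.

\section{Congruences at admissible primes}

Let $\ell$ be an admissible prime, with root $\beta=\beta_\pm$, and put $D=2^nn!$. Consider an unramified principal series of $\GSp_n(\QQ_\ell)$ whose parameter $t$ lifts $\bar\rho(\Frob_\ell)$. By \cite{Ro} it is irreducible unless $t^\beta=\ell$. In that case it has two constituents, each with $D/2$ independent Iwahori-fixed vectors.

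Let $K_\ell$ be an Iwahori subgroup. We call a form \emph{new at $\ell$} if $t^\beta=\ell$. By Theorem \ref{galois} (2), this happens exactly when $\rho_\Pi$ is ramified at $\ell$. Then the local representation is not spherical, and $\rho_\Pi(\sigma_\ell)=\exp(yX_\beta)$ with $X_\beta$ a root vector and $y\ne0$. A form which is new at $\ell$ is dense, by Lemma \ref{dense}.

We use the following results of \cite{Zh} and \cite{YZ}. The second is the local-global compatibility theorem stated in \cite[Section 1.2]{YZ}.

\begin{theorem}[Zhu, Yang-Zhu]\label{categorical}
Let $p>2n$ and $\ell\nmid2p$. Let $\mathrm{Loc}$ be the stack over $\bar\FF_p$ of unipotent $L$-parameters of $\QQ_\ell$ with values in $\GSpin_{2n+1}$. Let $\cF$ be the coherent Springer sheaf, that is, the direct image of the structure sheaf of the corresponding stack for a Borel subgroup. Let $\widetilde V$ be the vector bundle given by the spin representation.
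\begin{enumerate}
\item The Iwahori-Hecke algebra of $\GSp_n(\QQ_\ell)$ over $\bar\FF_p$ is $\End(\cF)$. Its center acts through the invariant functions of Frobenius.
\item For neat $K^\ell$ and Iwahori $K_\ell$, there are an ind-coherent sheaf $\mathfrak I$ on $\mathrm{Loc}$, with an action of the Hecke algebra of $K^\ell$, and an isomorphism
\[R\Hom(\widetilde V\otimes\cF,\mathfrak I)\cong R\Gamma_c(X_{K,\bar\QQ_\ell},\bar\FF_p)(d/2)[d].\]
It is equivariant for both Hecke algebras and for the Weil group of $\QQ_\ell$, which acts tautologically on $\widetilde V$.
\end{enumerate}
\end{theorem}

The modules $H$ and $H_c$ are supported at finitely many points of the Bernstein center, all lying over $\bar\rho(\Frob_\ell)$. We treat one point at a time. Let $\cH$ be the Iwahori-Hecke algebra over $\OO$ completed at this point, and $Z$ its center. The point is regular. So Bernstein's presentation gives $D$ orthogonal idempotents with sum $1$, such that $e\cH e'$ is free of rank one over $Z$ for any two of them.

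We take weight spaces with respect to $\Frob_\ell$, and put $N=\sigma_\ell-1$. We call $\nu$ a \emph{source} if $\nu+\beta$ is also a spin weight. Then exactly one of $\nu$ and $\nu+\beta$ is middle. Inertia acts unipotently, and monodromy multiplies Frobenius eigenvalues by $\ell$. So, by admissibility, $N$ maps $H_\nu$ to $H_{\nu+\beta}$ if $\nu$ is a source and kills $H_\nu$ otherwise.

\begin{proposition}\label{exact}
There is a primitive idempotent $e\in\cH$ such that, for every source $\nu$, the natural sequences
\begin{gather}
\bar H_{c,\nu}\xrightarrow{\ N\ }\bar H_{c,\nu+\beta}\longrightarrow\Hom_Z(e\cH,e\bar H_{c,\nu+\beta})\longrightarrow0,\label{ex1}\\
0\longrightarrow\cH e\otimes_Ze\bar H_\nu\longrightarrow\bar H_\nu\xrightarrow{\ N\ }\bar H_{\nu+\beta}\label{ex2}
\end{gather}
are exact. If a form new at $\ell$ occurs, then $e$ can be taken to be the spherical idempotent.
\end{proposition}
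\begin{proof}
Work first at the neat level $K'=\ker(K\to\GSp_n(\FF_p))$ with coefficients $\bar\FF_p$. Make the flat base change of Theorem \ref{categorical} to the completion $\bar Z$ of the ring of invariant functions at our point. Frobenius can then be conjugated into the maximal torus $\hat T$. The equation $\mathrm{Ad}(\Frob_\ell)\log\sigma_\ell=\ell\log\sigma_\ell$ forces $\log\sigma_\ell=yX_\beta$ with $xy=0$, where $x=t^\beta-\ell\in\bar Z$. Thus $\mathrm{Loc}$ becomes
\[[\mathrm{Spec}\,R/\hat T],\qquad R=\bar Z[y]/(xy).\]
The stack for the Borel subgroup has one component for each Borel subgroup containing $\hat T$. This component is the whole stack if $\beta$ is a root of the Borel subgroup, and is the locus $y=0$ otherwise. Hence
\[\cF=R^{D/2}\oplus(R/y)^{D/2}.\]

The sheaf $\widetilde V\otimes\cF$ is the sum of the twists of $\cF$ by the spin weights. Put $\mathbf H^a(-)=\mathrm{Ext}^a(-,\mathfrak I)_\frkm$, and let $\cF_\nu$ be the twist for which $\mathbf H^0(\cF_\nu)$ gives the $\nu$-part of the cohomology. Then $N$ is induced by the middle arrow of the exact sequence
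\[0\to\cF[y]_{\nu+\beta}\to\cF_{\nu+\beta}\xrightarrow{\ y\ }\cF_\nu\to(\cF/y)_\nu\to0,\]
where $\cF[y]$ is the kernel of $y$. Since $R[y]=xR\cong R/y$, both $\cF[y]$ and $\cF/y$ are sums of copies of $R/y$, which is a summand of $\cF$. By Theorem \ref{vanishing}, $\mathbf H^a$ vanishes on all four terms for $a>0$. Therefore
\[\mathbf H^0(\cF_\nu)\to\mathbf H^0(\cF_{\nu+\beta})\to\mathbf H^0(\cF[y]_{\nu+\beta})\to0\]
is exact. Choose $e$ with $e\cF\cong R/y$. Evaluation identifies $\Hom(R/y,\cF)\otimes_{\bar Z}R/y$ with $\cF[y]$, so this is \eqref{ex1} at level $K'$. Now tensor with the fibre of $\bar\VV$ and take coinvariants under $K/K'$. This operation is right exact, and computes $\bar H_c$ because $d$ is the top degree. This proves \eqref{ex1}.

The description of $\cF$ shows that $\cH$ has two conjugacy classes of primitive idempotents. One contains the spherical idempotent $e_0$. The adjoint for the Poincar\'e pairing fixes $Z$ and $e_0$, so it preserves both classes. Thus \eqref{ex2} is the dual of \eqref{ex1}.

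Finally suppose that $e_0\cF\cong R$. By good reduction, $N$ vanishes on $e_0\bar H_c$. The part of \eqref{ex1} belonging to the summand $R$ then gives $e_0\bar H_{c,\nu+\beta}\cong e\bar H_{c,\nu+\beta}$. So $H_{c,\nu+\beta}$ has $D$ times the rank of $e_0H_{c,\nu+\beta}$. The local representations in the boundary cohomology are irreducible principal series, since $t^\beta$ has absolute value $\ell^{\pm(j+1)/2}\ne\ell$ for them. Hence, by Lemma \ref{spin}, no new form occurs.
\end{proof}

\begin{proposition}[Level raising]\label{raise}
Let $K$ be a level which is Iwahori at $\Sigma$, and let $\mathbf u$ be $1$ or an idempotent given by Hecke operators at primes of the level. Let $\Pi$ be a form in $\mathbf uH_!(K)$ which is as in Lemma \ref{spin} and is new at every prime of $\Sigma$. Then there are an admissible prime $\ell$ of a prescribed sign $\pm$, and a form in $\mathbf uH_!(K\cap\mathrm{Iw}_\ell)$ which is new at every prime of $\Sigma\cup\{\ell\}$. We may require that a given non-zero class in $H^1(\QQ,\bar A_\pm^\vee(1))$ is non-zero at $\ell$.
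\end{proposition}
\begin{proof}
As $\rho_\Pi$ is semi-simple, for $v\in\Sigma$ there is $\gamma_v$ such that $\mathrm{tr}\,\rho_\Pi((\sigma_v-1)\gamma_v)\ne0$. The product of these traces defines an element $\theta$ of the Hecke algebra of $H_!$ at every level. It is non-zero at $\Pi$, and every form at which it is non-zero is new at all $v\in\Sigma$.

The $\Pi$-part of $H_!(K)$ has finitely many constituents $W$, and each has finitely many stable lattices up to homothety. So there is a constant $a$ such that, for any such lattice $L_0$, every stable sublattice not contained in $\varpi L_0$ contains $\varpi^aL_0$.

Take $\gamma$ from Lemma \ref{cheb} for $\rho_\Pi$. Then $\rho_\Pi(\gamma)^\beta=\chi(\gamma)$. Choose $\ell$ with $\Frob_\ell$ so close to $\gamma$ that $\ell$ is admissible, the given class is non-zero at $\ell$, and $x=\rho_\Pi(\Frob_\ell)^\beta-\ell$ satisfies
\begin{equation}\label{deep}
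\mathrm{ord}_\varpi(x)>D\cdot\mathrm{ord}_\varpi(\varpi^a\theta(\Pi)).
\end{equation}
Put $L=\mathbf uH_!(K\cap\mathrm{Iw}_\ell)$, and suppose that $\theta$ kills every form in $L$ which is new at $\ell$. Choose a surjection $\phi:eL\to L_0$ onto a lattice in some $W$, equivariant for $G_\QQ$, $Z$ and $\theta$, where $Z$ acts on $L_0$ through a character $Z\to\OO$. Put
\[P=\cH e\otimes_Z\OO,\qquad P'=\Hom_Z(e\cH,\OO).\]
These are free of rank $D$, and multiplication gives a map $\iota:P\to P'$. Its determinant is divisible by $x$. Indeed, the corresponding determinant over $Z$ vanishes on the divisor $t^\beta=\ell$, where the irreducible modules have dimension $D/2$.

Define $\Phi:L\to P'\otimes L_0$ by $\Phi(u)(h)=\phi(hu)$. By Lemma \ref{spin}, there are sources $\nu,\nu'$ such that $\nu$ and $\nu'+\beta$ are weights of $W$. Since $L$ is a quotient of $H_c$, \eqref{ex1} shows that $\Phi$ is onto in weight $\nu'+\beta$. Its image is stable under $G_\QQ$, so it contains $\varpi^aP'\otimes L_0$. Since $L$ is saturated in $H$, \eqref{ex2} shows that $\cH eL_\nu$ is saturated in $L_\nu$. By our assumption it therefore contains $\theta L_\nu$. Applying $\Phi$, we get
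\[\varpi^a\theta(\Pi)\,P'\otimes L_{0,\nu}\subset\iota(P)\otimes L_{0,\nu}.\]
So $\varpi^a\theta(\Pi)$ kills the cokernel of $\iota$, contrary to \eqref{deep}.
\end{proof}

\section{The Eisenstein ideal}

Let $K_\Sigma$ be the level which is Iwahori at $\Sigma$ and maximal elsewhere. We modify it at auxiliary primes, using a variant of the parahoric level structures of \cite{Th}.

Let $q$ be auxiliary of type $\epsilon$. Let $J\subset\GSp_n(\ZZ_q)$ be the parahoric subgroup with Levi quotient $\GL_2\times\GSp_r$. If $\epsilon=-1$, let $J^+$ be the kernel of $J\to\mathrm{PGL}_2(\FF_q)$. If $q\equiv1\bmod p^m$, let $\Delta_q$ be the quotient of $\FF_q^\times$ of order $p^m$, and let $J^+$ be the kernel of the map $J\to\Delta_q$ given by the determinant on $\GL_2$ divided by the similitude. Let $U_q$ be the normalized Hecke operator attached to the central element $q$ of $\GL_2\subset\SP_n$. Let $e_q$ be the projection onto the part where $U_q$ has the residual eigenvalue $\epsilon c^2$.

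\begin{lemma}\label{aux}
Let $\Pi_q$ be an irreducible local constituent of the cohomology at $\frkm$ which is spherical or has $e_q\Pi_q^{J^+}\ne0$. Then $\Pi_q$ is induced from an irreducible representation $\tau\otimes\tau'$ of $\GL_2\times\GSp_r$, where $\tau'$ is spherical and the parameter of $\tau$ has residual Frobenius eigenvalues $c,\epsilon c$. The space $e_q\Pi_q^{J^+}$ is the corresponding space of invariants in $\tau\otimes\tau'$. In particular $\dim e_q\Pi_q^J=\dim\Pi_q^{\GSp_n(\ZZ_q)}$.
\end{lemma}
\begin{proof}
By Jacquet's lemma, the part of $\Pi_q^{J^+}$ on which $U_q$ is invertible is the space of invariants in the Jacquet module. On a constituent $\tau\otimes\tau'$ of that module, $U_q$ acts by the central character of $\tau$ at $q$. The residual eigenvalues of the parameter of $\Pi_q$ are $c,\epsilon c,c^{-1},\epsilon c^{-1}$ and $\pm1$, and only the first two have product $\epsilon c^2$. For this choice of $\tau$, the roots outside the Levi subgroup take the residual values $\pm c^{\pm1}$ and $\epsilon c^{\pm2}$. None of these is $1$ or $q^{\pm1}$. So the representation induced from $\tau\otimes\tau'$ is irreducible, and $\tau\otimes\tau'$ is the only constituent of its Jacquet module with this residual eigenvalue of $U_q$.
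\end{proof}

Fix $\Sigma$. On $\ad^0\bar U$ impose the Fontaine-Laffaille condition at $p$ and the zero condition at $\Sigma$, and let $\kappa$ be the dimension of the dual Selmer group. For each $m\ge1$ there is a set $Q_m$ of $\kappa$ auxiliary primes $q\equiv1\bmod p^m$ such that no non-zero class of this dual group vanishes at all $q\in Q_m$. Indeed, let $L$ be the field cut out by $\bar U$, $\bar S$ and $\mu_{p^m}$. The central element $z_1$ of $\mathrm{Gal}(L/\QQ)$ acts on $\ad^0\bar U(1)$ by $c^2\ne1$. So non-zero classes stay non-zero on $G_L$, and we conclude as in Lemma \ref{cheb}, starting from an auxiliary element in the commutator subgroup of $G_\QQ$.

Let $Q$ be empty or one of the $Q_m$, and put $\Lambda=\OO[\prod_{q\in Q}\Delta_q]$. By \emph{level $\Sigma Q$} we mean that we replace $K_\Sigma$ by $J^+$ at each $q\in Q$ and apply all the $e_q$. We also fix an auxiliary prime $\ell_0$ of type $-1$, and define \emph{level $\Sigma Q\ell_0$} in the same way. Lemmas \ref{boundary} and \ref{aux} give two facts.
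\begin{itemize}
\item[(F1)] At either level, $H$, $H_c$ and $H^\md$ are free over $\Lambda$, and their ranks do not depend on $Q$. This remains true if $\Sigma$ is replaced by a subset.
\item[(F2)] For a form $\Pi$ and $q\in Q$, the element $\rho_\Pi(\sigma_q)$ acts by scalars $\eta,\eta^{-1},1$ on the parts where $\Frob_q$ has residual eigenvalues $c,c^{-1},\pm1$. Here $\eta$ is the eigenvalue of a generator of $\Delta_q$.
\end{itemize}
If $M(\Sigma')$ denotes one of our spaces of cusp forms with $\Sigma$ replaced by $\Sigma'$, the part of $M(\Sigma)$ which is new at every prime of $\Sigma$ has dimension
\begin{equation}\label{new}
\sum_{\Sigma'\subset\Sigma}(-D)^{\#(\Sigma\setminus\Sigma')}\dim M(\Sigma').
\end{equation}

Now let $\cP$ be a non-empty set of forms of level $\Sigma Q$ or $\Sigma Q\ell_0$. Put $\varepsilon=0$ in the first case and $\varepsilon=1$ in the second. Put $\cK=\prod_{\Pi\in\cP}\bar\QQ_p$ and $\rho=\prod\rho_\Pi$. Let $\TT\subset\cK$ be the $\OO$-algebra generated by the traces of $\rho$. It is a quotient of the Hecke algebra, it is local with maximal ideal $\frkm$, and it is a $\Lambda$-algebra by (F2). By \cite[Theorem 1.4.4]{BC1}, in a suitable basis
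\begin{equation}\label{gma}
\cE:=\TT[\rho(G_\QQ)]=\begin{pmatrix}\TT&B&B_2\\C&\TT&B\\C_2&C&\TT\end{pmatrix}.
\end{equation}
The diagonal blocks have sizes $2,2r+1,2$ and reduce to $\bar U,\bar S,\bar U^\vee$. Each block consists of all matrices with entries in the indicated finite $\TT$-submodule of $\cK$.

To be precise, we take the three block idempotents to be polynomials in $\rho(\gamma)$, where $\gamma$ is an admissible element or $\Frob_{\ell_0}$, and we diagonalize $\rho(\gamma)$ in each block where its residual eigenvalues are distinct. We say that the basis is \emph{adapted to $\gamma$}. The adjoint for the quadratic form preserves $\cE$ and exchanges the outer idempotents. By the Skolem-Noether theorem we may take the Gram matrix to be block anti-diagonal with blocks $1_2,J_0,1_2$ and $J_0\in\GL_{2r+1}(\TT)$. This explains why $B$ and $C$ occur twice in \eqref{gma}.

The \emph{Eisenstein ideal} is $I=BC+B_2C_2\subset\frkm$.

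\begin{lemma}\label{generators}
Put $h_\pm=h_\pm(\Sigma)$.
\begin{enumerate}
\item The modules $B/B_2C$, $C/BC_2$, $B_2/B^2$ and $C_2/C^2$ are generated by $h_+$, $h_-$, $\varepsilon$ and $1+\varepsilon$ elements, respectively.
\item There are $h_++\varepsilon$ elements $u_a\in B_2$ and $h_-+1+\varepsilon$ elements $u_b'\in C_2$ such that the products $u_au_b'$ generate an ideal containing a power of $I$. The exponent depends only on $h_\pm$.
\item If $\varepsilon=0$, then $B_2=B^2$, $I=BC$, the module $B$ is non-zero and generated by $h_+$ elements, and every form in $\cP$ is dense.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \cite[Theorem 1.5.5]{BC1}, the $\FF$-duals of the four modules embed in the groups $H^1(\QQ,-)$ of $\bar A_+$, $\bar A_-$, $\bar U\otimes\bar U$ and $\bar U^\vee\otimes\bar U^\vee$. The resulting extensions are $\cE$-modules, so they are Fontaine-Laffaille at $p$. Orthogonality gives, for the blocks of an element $g$ of the image,
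\[g_{11}\,{}^tg_{13}+g_{13}\,{}^tg_{11}+g_{12}J_0^{-1}\,{}^tg_{12}=0.\]
So the third group of classes lies in the alternating part $\FF(-j-1)$, and similarly the fourth lies in $\FF(j+1)$.

All these classes are unramified at $q\in Q$, since $\rho(\sigma_q)\in1+\frkm\cE$ by (F2). At any other prime $v\ne p$, a class can be ramified only if $\Frob_v$ has the eigenvalue $v$ on the coefficient module. Thus the classes in $\bar A_\pm$ can be ramified only at $\Sigma_\pm$, and those in $\FF(\pm(j+1))$ only at $\ell_0$. This proves the first two bounds.

The prime $\ell_0$ adds at most one dimension in the last two cases, so let $\varepsilon=0$. We have $H^1_f(\QQ_p,\OO(-j-1))=0$. Hence a class in $\FF(-j-1)$ is unramified everywhere, and it vanishes by Herbrand's theorem and (C.3). By Poitou-Tate duality and (C.3), $H^2(\ZZ[1/p],\FF(j+1))=0$. So $H^1(\ZZ[1/p],\FF(j+1))$ has dimension one.

(2) Give $B,C,B_2,C_2$ the degrees $1,-1,2,-2$, and lift the generators in (1). A product of three or more factors with total degree in $\{\pm1,\pm2\}$ has a subproduct of degree zero, which lies in $I$. By (1) and Nakayama's lemma, the four modules are therefore spanned by monomials of length at most two in the generators. So $I$ is generated by a bounded number of monomials of degree zero. Let the $u_a$ be the squares of the generators of degree $1$ together with the generators of degree $2$, and define the $u_b'$ likewise. The square of each of our monomials of degree zero is a product of elements $u_au_b'$.

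(3) By (1), $B_2=B^2$. Hence $B_2C\subset\frkm B$ and $B_2C_2\subset BC$. For the rest, we may take $\cP=\{\Pi\}$. If $B=0$, then $B_2=0$, and $\rho_\Pi$ has a quotient lifting $\bar U$. Its determinant has Hodge-Tate weight $-j-1$, which contradicts purity. So $B\ne0$, and $\Pi$ is dense by Lemma \ref{dense}.
\end{proof}

We next bound the number of generators of $I$ from below. For each $m$, let $\cP_m$ be a set of forms of level $\Sigma Q_m$, or of level $\Sigma Q_m\ell_0$. We attach the index $m$ to the objects defined above. Let $\cA\subset\prod_m\cK_m$ be the ring of sequences whose $m$-th term satisfies a monic equation over $\Lambda_m$ of degree bounded independently of $m$. By (F1) and the Cayley-Hamilton theorem, $\cA$ contains $\prod_m\TT_m$.

\begin{proposition}\label{krull}
Suppose that the forms in $\cP_m$ are new at every prime of $\Sigma$, and that $\Lambda_m\to\TT_m$ is injective for every $m$. Let $Y_1,\ldots,Y_s\in\prod_m\frkm_m$. If $\prod_mI_m$ lies in the radical of $(\varpi,Y_1,\ldots,Y_s)\cA$, then $\#\Sigma\le s$.
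\end{proposition}
\begin{proof}
Modulo $I_m$, the first two diagonal blocks of \eqref{gma} give deformations $\rho_U$ of $\bar U$ and $\rho_S$ of $\bar S$, whose traces generate $\TT_m/I_m$. They are Fontaine-Laffaille, and $\rho_S$ is orthogonal. Both are unramified at $v\in\Sigma$, because $\Frob_v$ does not have the eigenvalue $v$ on $\ad\,\bar U$ or $\mathfrak{so}(\bar S)$. For the same reason $\rho_U$ is unramified at $\ell_0$. By Lemma \ref{aux} and (F2), $\rho_S$ and $\det\rho_U$ are unramified outside $p$. In particular $\det\rho_U=\chi^{-j-1}$.

Let $R_S$ be the universal ring for orthogonal Fontaine-Laffaille deformations of $\bar S$ unramified outside $p$. It is finite over $\OO$. This is the finiteness theorem \cite[Theorem 2.3.2 and Lemma 1.2.3]{BLGGT}, applied over a suitable imaginary quadratic field; here $\bar S$ has the automorphic lift $S$ and has adequate image by (C.1) and (C.2). So a fixed power of the maximal ideal $\frkm_S$ of $R_S$ lies in $\varpi R_S$.

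Over the $\FF$-algebra $\TT_m/(I_m,\frkm_S)$, the deformation $\rho_S$ is constant. For $v\in\Sigma$ the relation $t^\beta=v$ holds in $\TT_m$. It shows that one eigenvalue of $\rho_U(\Frob_v)$ is constant, and hence that $\rho_U|G_{\QQ_v}$ is constant. So the tangent space of this algebra embeds in the Selmer group of $\ad^0\bar U$ with the zero condition at $\Sigma$ and no condition at $Q_m$. By the choice of $Q_m$ and the Greenberg-Wiles formula, that group has dimension $\kappa-\#\Sigma$. Choose sequences $x_1,\ldots,x_{\kappa-\#\Sigma}\in\prod\frkm_m$ whose terms generate the maximal ideals of these algebras.

Write $\Lambda_m$ as a quotient of $\Lambda_\infty=\OO[[X_1,\ldots,X_\kappa]]$, and let $\mathfrak n$ be the maximal ideal of $\Lambda_\infty$. By what we have shown, a power of each $X_a$ is an $\cA$-linear combination of $\varpi$, the $Y$'s and the $x$'s. Let $\cA_m\subset\cK_m$ be the $\Lambda_m$-algebra generated by the $m$-th terms of the $Y$'s, the $x$'s and the coefficients in these relations. It is a faithful $\Lambda_m$-module with a bounded number of generators. For each $b$, the algebras $\cA_m/\mathfrak n^b$ with their marked elements fall into finitely many isomorphism classes. A diagonal argument gives a finite $\Lambda_\infty$-algebra $\cA_\infty$ as their limit.

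The Fitting ideal of $\cA_m$ over $\Lambda_m$ is zero. Hence so is that of $\cA_\infty$ over $\Lambda_\infty$, and $\dim\cA_\infty=\kappa+1$. The elements $\varpi$, $Y_a$, $x_b$ lie in the Jacobson radical of $\cA_\infty$, and generate an ideal containing a power of $\mathfrak n$. Krull's height theorem gives $\kappa+1\le1+s+\kappa-\#\Sigma$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We call $\Sigma$ \emph{modular} if $H_!(K_\Sigma)\ne0$. We begin with Mazur's principle.

\begin{lemma}\label{mazur}
Let $v\in\Sigma$, and suppose that $\Sigma\setminus\{v\}$ is not modular. Let $\cP$ be a set of forms of level $\Sigma Q$. In a basis adapted to $\Frob_v$, write $\rho(\sigma_v)=\exp(yX_\beta)$. Put $E=B$ if $v\in\Sigma_+$, and $E=C$ if $v\in\Sigma_-$. Then $y\in E\cap\cK^\times$, and every element of $y^{-1}E$ satisfies a monic equation over $\Lambda$ whose degree is bounded independently of $Q$.
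\end{lemma}
\begin{proof}
We normalize $X_{\pm\beta}$ to be part of an $\mathfrak{sl}_2$-triple with non-zero entries in $\TT^\times$. Then $y\in E$. By (F1), $H^\md$ vanishes at level $(\Sigma\setminus\{v\})Q$. By Lemma \ref{generators} (3), so does $H_!$. Let $L$ be the module $H_!$ at level $\Sigma Q$. Every form in $L$ is new at $v$, so $y$ is invertible. By Lemma \ref{spin}, all the $L_\nu$ have the same rank.

We claim that $N:L_\nu\to L_{\nu+\beta}$ is bijective for every source $\nu$. If $\nu$ is middle, the spherical part of $H_\nu$ vanishes by Lemma \ref{middle}. So $N$ is injective modulo $\varpi$ by \eqref{ex2}, and hence bijective. If $\nu+\beta$ is middle, apply the same argument to the source $-\nu-\beta$ in the Poincar\'e dual of $L$. This dual is cut out of $H_!$ by the adjoints of the $e_q$, and it has no spherical vectors either.

Define $N^-\in\End_\Lambda(L)$ to be the inverse of $N$ on each $L_{\nu+\beta}$, and zero on the other weight spaces. By a dimension count it preserves every Galois-stable subspace of $L\otimes\bar\QQ_p$. On each constituent $W$ it acts as $y^{-1}X_{-\beta}$.

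Now consider $L\otimes_\Lambda L(w)$. It has a bounded number of generators over $\Lambda$, because $L$ is a quotient of $H_c$. Let $G_\QQ$ act diagonally, the Hecke algebra on the first factor, and $N^-$ as $N^-\otimes1+1\otimes N^-$. By Lemma \ref{spin}, each $\rho_\Pi$ is a subquotient of this module over $\bar\QQ_p$, with $N^-$ acting as $y^{-1}X_{-\beta}$. Let $a\in E$. By \eqref{gma}, some element $\xi$ of the group ring of $G_\QQ$ over the Hecke algebra acts on $\rho$ as $a$ times a matrix unit of weight $\beta$. Multiplying $\xi$ by a unit, we find that $\xi N^-$ has the eigenvalue $a/y$ on every $\rho_\Pi$. The Cayley-Hamilton theorem for $\xi N^-$ gives the equation.
\end{proof}

\begin{proposition}\label{remove}
Suppose that some form of level $K_\Sigma$ is new at every prime of $\Sigma$. Let $v\in\Sigma$, and suppose that $\Sigma\setminus\{v\}$ is not modular.
\begin{enumerate}
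\item If $v\in\Sigma_+$, then $\delta_+(\Sigma)=\delta_+(\Sigma\setminus\{v\})$.
\item If $v\in\Sigma_+$, then $\#\Sigma_+\le\delta_-(\Sigma)+1$.
\item If $v\in\Sigma_-$, then $\#\Sigma_-\le\delta_+(\Sigma)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Take $Q=\emptyset$ and a single form, so that $\TT=\OO$. By Lemma \ref{mazur}, $B=y\OO$. Since $B_2C\subset\varpi B$, the quotient $B/\varpi B$ gives a Selmer class of $\bar A_+$ as in Lemma \ref{generators}, and this class is ramified at $v$. So $h_+(\Sigma)=h_+(\Sigma\setminus\{v\})+1$. Now apply Lemma \ref{wiles}.

For the other assertions, let $\cP_m$ be the set of forms of level $\Sigma Q_m$ which are new at every prime of $\Sigma$. By (F1) and \eqref{new}, every character of $\prod\Delta_q$ occurs in the new part of $H^\md$ with the same multiplicity. This multiplicity is positive, so $\Lambda_m\to\TT_m$ is injective. Lemma \ref{mazur} says that every sequence of elements of $y^{-1}E$ lies in $\cA$.

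(2) Since $B_2=B^2$, the elements $u_a$ of Lemma \ref{generators} lie in $y^2\cA$. So Proposition \ref{krull} applies to the elements $y^2u_b'$. It gives $\#\Sigma\le h_-(\Sigma)+1$.

(3) Let $b_1,\ldots,b_{h_+}$ generate $B$. Then $I=\sum b_aC$, so Proposition \ref{krull} applies to the elements $yb_a$. It gives $\#\Sigma\le h_+(\Sigma)$. In both cases Lemma \ref{wiles} finishes the proof.
\end{proof}

The prime $\ell_0$ is not admissible and needs another argument. We use the congruence between the Steinberg and cuspidal types, familiar from \cite{DT}. For a finite $\OO[\mathrm{PGL}_2(\FF_{\ell_0})]$-module $\tau$, put
\[M(\tau)=H^\md\otimes_{\OO[\mathrm{PGL}_2(\FF_{\ell_0})]}\tau,\]
where $H^\md$ is taken at level $\Sigma Q\ell_0$. This functor is exact, because $H^\md$ is projective over $\Lambda[\mathrm{PGL}_2(\FF_{\ell_0})]$. If $\tau$ is a lattice, $M(\tau)$ is free over $\Lambda$ of rank independent of $Q$. Let $\mathrm{Ind}$ be the module of functions on $\mathbb P^1(\FF_{\ell_0})$.

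\begin{proposition}\label{remove0}
Suppose that $\delta_\pm(\Sigma)=0$ and $\#\Sigma_\pm\ge3$. Suppose that, for $Q=\emptyset$, some form in $M(\mathrm{Ind})$ is new at every prime of $\Sigma$. Then $\Sigma$ is modular.
\end{proposition}
\begin{proof}
Suppose not. By Lemma \ref{aux}, $M(\mathbf 1)=0$ for every $Q$. Let $\Theta$ be the cuspidal representation of $\mathrm{PGL}_2(\FF_{\ell_0})$ attached to a character of $\FF_{\ell_0^2}^\times$ of order $p$. On the corresponding inertial type, $\sigma_{\ell_0}$ has eigenvalues $\zeta^{\pm1}$, with $\zeta$ a primitive $p$-th root of unity. We realize $\Theta$ over an unramified extension of $\ZZ_p[\zeta+\zeta^{-1}]$, in which $\varpi_0=(\zeta-\zeta^{-1})^2/4$ is a prime element. Over this ring, the constituents of $\mathrm{Ind}/\varpi_0$ are $\mathbf 1,\mathbf 1$ and $\Theta/\varpi_0$. So there is a Hecke-equivariant isomorphism
\begin{equation}\label{types}
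M(\Theta)/\varpi_0\cong M(\mathrm{Ind})/\varpi_0 .
\end{equation}

Let $\cP$ consist of the forms in $M(\Theta)\oplus M(\mathrm{Ind})$, and take a basis adapted to $\Frob_{\ell_0}$. The residual eigenvalue $c$ belongs to $\bar U$, and $-c$ belongs to $\bar U^\vee$. On the plane spanned by the two eigenvectors we have
\[\rho(\sigma_{\ell_0})=\begin{pmatrix}*&y\\y'&*\end{pmatrix},\qquad y\in B_2,\quad y'\in C_2.\]
For a form in $M(\Theta)$, Frobenius has trace zero on this plane and inverts $\rho(\sigma_{\ell_0})$. So both diagonal entries are $(\zeta+\zeta^{-1})/2$, and $yy'=\varpi_0$. For a form in $M(\mathrm{Ind})$, the representation $\tau$ of Lemma \ref{aux} is an unramified twist of the Steinberg representation. So exactly one of $y,y'$ vanishes. The two cases are distinguished by the residual eigenvalue $\pm c$ of Frobenius on the inertia invariants, hence by the Iwahori-Hecke operator of $\mathrm{diag}(\ell_0,1)\in\GL_2$. Thus $M(\mathrm{Ind})$ is the direct sum of a Hecke module killed by $yC_2$ and one killed by $y'B_2$.

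Put $M=M(\Theta)$. By \eqref{types}, $M=M_1+M_2$ with $yC_2M_1\subset\varpi_0M$ and $y'B_2M_2\subset\varpi_0M$. Let $u\in B_2$ and $u'\in C_2$. On $M$ we have $(y'u)(yu')=\varpi_0uu'$. Since $M$ is torsion-free, we get $uu'M_1\subset y'uM$ and $uu'M_2\subset yu'M$. By the determinant trick,
\begin{equation}\label{rad}
(uu')^{\mathrm{rank}_\Lambda M}\in(y'u,\ yu')
\end{equation}
in the Hecke algebra of $M$.

Now let $\cP_m$ be the set of forms in $M$, for $Q=Q_m$, which are new at every prime of $\Sigma$. The isomorphism \eqref{types} also holds for the subsets of $\Sigma$. So \eqref{new} shows that $\Lambda_m\to\TT_m$ is injective. Take the elements $u_a,u_a'$ of Lemma \ref{generators}, and extend both lists by zeros to the length
\[s=\max(\#\Sigma_++1,\ \#\Sigma_-+2).\]
Put $Y_a=y'u_a+yu_a'$. The product of the two summands is divisible by $\varpi_0$ in $\TT_m$, so the square of each lies in $(\varpi,Y_a)$. By \eqref{rad} and Lemma \ref{generators} (2), Proposition \ref{krull} applies. It gives $\#\Sigma\le s$, which is false.
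\end{proof}

\begin{lemma}\label{seed}
Let $K$ be maximal away from $\ell_0$, and let $K_{\ell_0}\subset J$ be the inverse image of a Borel subgroup of $\mathrm{PGL}_2(\FF_{\ell_0})$. Then $e_{\ell_0}H_!(K)$ contains a form for which the group $\cG$ of Lemma \ref{spin} is $\SO_4\times\SO_{2r+1}$.
\end{lemma}
\begin{proof}
Since $j$ is even, $p$ divides $\ell_0^{j+2}-1$. By \cite[Theorem 1.1]{DF}, there is an eigenform $g\in S_{j+2}(\Gamma_0(\ell_0))$ with $\bar\rho_g^{\rm ss}=\mathbf 1\oplus\bar\chi^{-j-1}$. By \cite{Ra}, $f\boxtimes g$ is a cuspidal representation of $\GL_4$ of orthogonal type. The $A$-parameter $\psi_F$ is cuspidal, as $S$ is irreducible. Consider $(f\boxtimes g)\boxplus\psi_F$, and take at each place the member of the local packet with trivial character. By Arthur's multiplicity formula, this gives a discrete automorphic representation $\Pi$. It is in the discrete series at $\infty$, it is spherical outside $\ell_0$, and at $\ell_0$ it is as in Lemma \ref{aux}, with $\tau$ an unramified twist of the local component of $g$. Its Galois representation $\rho_f\otimes\rho_g(\lambda)\oplus S$ reduces to $\bar\rho$. So $\Pi$ occurs in $e_{\ell_0}H_!(K)$.

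The Lie algebra of $\cG$ is a subrepresentation of $\ad^0\rho_f\oplus\ad^0\rho_g\oplus\mathfrak{so}(S)$. The non-zero summands are irreducible, by (C.2) and because $g$ has no complex multiplication. They are pairwise non-isomorphic, as their reductions show. The Hodge-Tate weights show that the Lie algebra projects non-trivially to each of them. So it is the whole sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $G$ satisfies (H). It gives a form of level one. By Lemma \ref{generators} (3), this form is dense and $h_+(\emptyset)\ge1$. So $\Sel(\QQ,T)\ne0$ by Lemma \ref{wiles}.

Conversely, suppose that $\delta:=\delta_+(\emptyset)$ is positive. We consider only sets $\Sigma$ in which every $v\in\Sigma_+$ satisfies $\delta_+(\{v\})<\delta$. Proposition \ref{raise} can supply such primes, since there is a non-zero Selmer class. It can also supply a prime which lowers $\delta_\pm(\Sigma)$ by one whenever this number is positive.

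Apply Proposition \ref{raise} repeatedly, with $\mathbf u=e_{\ell_0}$, starting from the form in Lemma \ref{seed}. We reach a set which satisfies the assumptions of Proposition \ref{remove0}. So a modular set exists. Choose a modular $\Sigma$ for which $(\#\Sigma_+,\#\Sigma_-)$ is least in the lexicographic order. Then every form of level $K_\Sigma$ is new at every prime of $\Sigma$.

Suppose that $\#\Sigma_+\ge2$. Raise the level at primes of sign $-$ until we reach a set $\Sigma'$ with $\delta_-(\Sigma')=0$. By Proposition \ref{remove} (2), $\Sigma'\setminus\{v\}$ is modular for $v\in\Sigma_+$. This contradicts minimality.

Suppose that $\Sigma_+=\{v\}$. Then Proposition \ref{remove} (1) gives $\delta_+(\{v\})=\delta$, contrary to our choice of primes. Hence $\Sigma_+=\emptyset$.

Suppose that there is a prime $v\in\Sigma_-$. Raise the level at a set $\Sigma''$ of $\delta$ primes of sign $+$ with $\delta_+(\Sigma'')=0$. By Proposition \ref{remove} (3), the set $(\Sigma\setminus\{v\})\cup\Sigma''$ is modular. Take a minimal modular subset of it. For every $\Sigma^\circ\subset\Sigma''$ we have $\delta_+(\Sigma^\circ)=\delta-\#\Sigma^\circ$. So, by Proposition \ref{remove} (1), the minimal subset contains no prime of $\Sigma''$. It is therefore contained in $\Sigma\setminus\{v\}$, which again contradicts minimality.

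Thus $\Sigma=\emptyset$, and there is a form of level one. It is dense by Lemma \ref{generators} (3). Hence its $A$-parameter is a single cuspidal representation of $\GL_{2n+1}$, unramified at every prime. The global component group is trivial, so Arthur's multiplicity formula allows the holomorphic discrete series at $\infty$ (cf.\ \cite[Appendix A]{ACIKY1}). This gives a Hecke eigenform $G\in S_{\bf k}(\SP_n(\ZZ))$ satisfying (H).
\end{proof}

\section{Proof of Corollary \ref{spinor}}

By \cite{Ta}, the spinor $L$-function of $G$ is that of a $\GSpin_{2n+1}$-valued representation $\tilde\rho_G$. It lifts $\rho_{G,\St}$, has similitude $\chi^{-w}$, and is unramified outside $p$. Its spin representation is crystalline at $p$ with weights in $[-w,0]$. Let $\rho_F$ be the usual two-dimensional representation if $n=3$, and the trivial character if $n=2$. Then
\[\bar\rho_F\otimes(\bar\rho_f\oplus\bar\chi^{-\lambda}\oplus\bar\chi^{-\mu})\]
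is the spin representation of a lift of $\bar\rho$ with similitude $\bar\chi^{-w}$. By (H), the semi-simplified reduction of $\mathrm{spin}\circ\tilde\rho_G$ is its twist by a character $\eta$ which is unramified outside $p$ and satisfies $\eta^2=1$.

Suppose that $\eta\ne1$. Then $\eta=\bar\chi^{-(p-1)/2}$. If $n=2$, the constituent $\bar\chi^{-\lambda}\eta$ has tame inertia weight $\lambda+(p-1)/2$, which lies strictly between $w$ and $p-1$. If $n=3$, the twist adds $(p-1)/2>w$ to every tame inertia weight, and the sums are less than $p-1$. Both are impossible, because the tame inertia weights lie in $[0,w]$ by \cite{FL}. So $\eta=1$, and the corollary follows by taking traces of $\Frob_\ell^{-1}$. \qed

\end{document}
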